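\documentclass[12pt,a4paper]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{nc}{Notation and Convention}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bI}{\mathbf I}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fU}{\mathfrak U}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ev}{\mathrm{ev}}
\begin{document}

\title{Effective Lang-Vojta conjecture over function fields}
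\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an effective form of Vojta's conjecture over function fields of curves over $\Qb$, for all log smooth pairs in all dimensions. An algorithm produces equations for the exceptional set, and the additive constant is explicit. We also show that Lang's exceptional set of a projective variety is computable, and that the integral points of a hyperbolic variety over a function field can be determined.
\end{abstract}

\section{Introduction and Main result}

This paper is about finding the integral points of a variety over a function field, in the situations where the Lang-Vojta conjecture says that there are few of them.

\subsection{Lang-Vojta conjecture over function fields}\label{ss-conj}
Let $\pi:X\to C$ be a surjective morphism from a smooth projective variety to a smooth projective curve. Fix a simple normal crossing (SNC) divisor $D$ and an ample line bundle $A$ on $X$, and a finite set $S\subset C$. Let $Y\not\subset D$ be an irreducible curve of degree $e>0$ over $C$, with normalization $\nu:\widetilde Y\to X$. Put
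\begin{gather*}
h_{L}(Y)=\frac{\deg\nu^*L}{e},\qquad
N^{(1)}_S(D,Y)=\frac{|\nu^{-1}(D)\setminus(\pi\nu)^{-1}(S)|}{e},\\
d_C(Y)=\frac{2g(\widetilde Y)-2}{e}-(2g(C)-2).
\end{gather*}

\begin{conj}[Vojta; see {\cite[Conjecture 1.4]{A}}]\label{conj}
For all $\epsilon>0$ and $r\ge1$ there is a proper closed subset $Z\subset X$ such that
\[
N^{(1)}_S(D,Y)+d_C(Y)\ge h_{K_X+D}(Y)-\epsilon h_A(Y)-O(1)
\]
whenever $e\le r$ and $Y\not\subset Z$.
\end{conj}

If $K_X+D$ is big over $C$, it follows that the $S$-integral sections outside a proper closed subset have bounded height. This is the Lang-Vojta conjecture. To find those sections one has to know both the closed subset and the bound.

\subsection{Earlier work}
For families of curves, Conjecture \ref{conj} is due to McQuillan and to Yamanoi \cite{Y}. Cases related to tori and their ramified covers are treated in \cite{CZ} and \cite{GNSW}. Miyaoka \cite{M08} bounds explicitly the degree of a curve of given genus on a minimal surface of general type with $c_1^2>c_2$. Abe \cite{A} considers a very general divisor on $\PP^n\times C$ of relative degree $d>(3n+3)/2$. He obtains the inequality with $h_{K_X+D}$ divided by $d-n-1$, with an explicit constant and an explicit exceptional set.

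In December 2026, proofs of Vojta's conjecture were announced by Alp\"oge and a collaborator (see \cite[\S1.2]{GHX}) and by OpenAI \cite{OAI}. The latter includes the geometric Lang conjecture. There is also a preprint of Peng \cite{P} on the truncated inequality over function fields. We therefore claim no priority for the existence of $Z$. We know these works only through \cite{CFT}, \cite{GHX} and \cite{LZZ}, where no effective statement is attributed to them. We do not use them, and we cannot compare our method with theirs.

\subsection{Main result}
In statements about algorithms the ground field is $\Qb$.

\begin{thm}\label{thm-main}
There is an algorithm which takes a smooth projective variety $X$, an SNC divisor $D$, an ample line bundle $A$, a rational $\epsilon>0$ and an integer $r$, and returns equations for a proper closed subset $Z\supset D$ with the following property. If $Y$ is a smooth projective curve of gonality at most $r$, and $\nu:Y\to X$ is non-constant with $\nu(Y)\not\subset Z$, then
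\begin{equation}\label{eq-main}
\deg\nu^*(K_X+D)\le 2g(Y)-2+|\nu^{-1}(D)|+\epsilon\deg\nu^*A.
\end{equation}
\end{thm}

\begin{cor}\label{cor-main}
Conjecture \ref{conj} holds with a computable $Z$, and with the number $2g(C)-2+|S|$ in place of $O(1)$.
\end{cor}

For a projective variety $X$, let $\Sp(X)$ be Lang's exceptional set, the Zariski closure of the union of the positive-dimensional subvarieties that are not of general type.

\begin{thm}\label{thm-lang}
For each $n$ there are algorithms for the following tasks in dimension at most $n$.
\begin{enumerate}
\item Given $(X,\pi,D,A,S)$ as in \S\ref{ss-conj}, find a number $c$ and subvarieties $V_1,\dots,V_s$ dominating $C$ such that the generic fibres of the $V_i\setminus D$ are positive-dimensional and not of log general type, and
\[
h_A(Y)\le c\,\bigl(N^{(1)}_S(D,Y)+d_C(Y)+1\bigr)
\]
for all $Y\not\subset D\cup\bigcup V_i$, of any positive degree over $C$.
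\item Given a projective variety $X$, find equations for $\Sp(X)$.
\end{enumerate}
\end{thm}

Sections of bounded height form a computable scheme of finite type, so (1) determines all $S$-integral sections outside $\bigcup V_i$. In particular, Hilbert's tenth problem over $\Qb(C)$ has a positive solution for projective varieties all of whose subvarieties are of general type. By (2), this hyperbolicity property is decidable for varieties over $\Qb$.

\subsection{Outline of the proof}
We first show that the curves violating a weaker inequality lie on a divisor of explicitly bounded degree (Theorem \ref{thm-core}). For this we reduce finitely many of them modulo a large prime $p$. Since they come from characteristic zero, they lift to a space of Witt vector points of $X$. On this space we construct a section of roughly $-(K_X+D)$, which must vanish to high order along the lifted curves. A zero estimate shows that the locus of high vanishing lies over a subset of $X$ of bounded degree. It works because the vector fields of lowest level generate all others by $p$-th powers.

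The prime depends on the curves, so this gives no equations. We get equations by a descent through bounded families of subvarieties, in which the exceptional set appears as a set of critical values. Finally we obtain the coefficient one in \eqref{eq-main} by reducing to rational curves on Hilbert schemes.

Several ideas are borrowed. The use of Witt vector points as jets goes back to Raynaud and Buium \cite{B}. The construction of the section adapts Demailly's probabilistic argument \cite{D}, in an algebraic form close to Cadorel's \cite{Ca}. Differentiating jet differentials is Siu's idea. The zero estimate follows Philippon \cite{Ph} and Faltings \cite{F}, and the covering argument in \S\ref{ss-main} is Vojta's \cite{V}.

\subsection{Organization of the paper}
Section \ref{s-prelim} introduces the jet space. Section \ref{s-setting} states the core theorem and two propositions in characteristic $p$. These are proved in Sections \ref{s-section} and \ref{s-zero}, and the core theorem in Section \ref{s-core}. Section \ref{s-main} constructs the algorithms. Section \ref{s-rem} discusses hypersurfaces and the limits of the method.

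\begin{nc}
We often write line bundles additively, and $L\cdot Y$ for $\deg\nu^*L$. Inverse images $f^{-1}(D)$ are reduced. In Sections \ref{s-prelim}--\ref{s-core}, $c$ denotes a computable positive constant depending only on $n$, which may change from line to line. If $V$ is reduced and projective of pure dimension $e$, and $A$ is very ample, then
\begin{equation}\label{eq-h0}
h^0(V,tA)\le(e+1)(A^e\cdot V)\,t^e\qquad(t\ge1).
\end{equation}
Our algorithms use elimination theory, coherent cohomology, Hilbert schemes and constructive resolution of singularities \cite{BM}. An object which is known to exist, and whose required properties can be checked, is found by exhaustive search.
\end{nc}

\section{Preliminaries}\label{s-prelim}

\subsection{Witt vectors}
Fix $\ell\ge1$ and a prime $p$. Put $k=\overline{\mathbb F}_p$ and $W=W(k)$. For a $k$-algebra $R$, let $\bW=\bW(R)$ be the ring of Witt vectors $a=(a_0,\dots,a_\ell)=\sum V^j[a_j]$, and let $\bI$ be the ideal $\{a_0=0\}$. We have
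\begin{equation}\label{eq-VV}
V^i[a]\cdot V^j[b]=V^{i+j}[a^{p^j}b^{p^i}].
\end{equation}
Hence $\bI^{\ell+1}=0$. The group $1+\bI$ is killed by $p^\ell$. So for $p\nmid m$, each of its elements has a unique $m$-th root in $1+\bI$, and this root is a power of the element.

An \emph{order function} is a map $v:R\to\mathbb R\cup\{\infty\}$ with $v(0)=\infty$, $v(k^\times)=0$, $v(a+b)\ge\min(v(a),v(b))$ and $v(ab)\ge v(a)+v(b)$. Put $R^\circ=\{v\ge0\}$. For $\alpha\in\mathbb R$ and $\beta\ge0$, put
\[
\bW^{\alpha,\beta}=\{a\in\bW\mid v(a_j)\ge-p^j(\alpha+\beta j)\text{ for all }j\}.
\]

\begin{lem}\label{lem-witt}
(1) $\bW^{\alpha,\beta}$ is an additive group, and $\bW^{\alpha,\beta}\bW^{\alpha',\beta}\subset\bW^{\alpha+\alpha',\beta}$.

(2) $\bI\cap\bW^{\alpha,\beta}\subset\bW^{\alpha-\gamma,\beta+\gamma}$ for $\gamma\ge0$.

(3) Let $\fU\to\mathbb A^n_W$ be \'etale. If $x\in\fU(\bW)$ has its reduction in $\fU(R^\circ)$ and its coordinates in the ring $\bW^{0,\beta}$, then $x\in\fU(\bW^{0,\beta})$.
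\end{lem}
\begin{proof}
Give the component of index $i$ the weight $p^i$. The $j$-th component of a sum or a difference is homogeneous of weight $p^j$ in the components of index at most $j$. Together with \eqref{eq-VV} this gives (1). Statement (2) is clear. For (3), note that $\bW^{0,\beta}\to R^\circ$ is surjective with nilpotent kernel, and use the existence and uniqueness of \'etale lifts.
\end{proof}

\subsection{Logarithmic jets}\label{ss-jets}
Let $\fX$ be smooth and projective over $W$ of relative dimension $n$, with a relatively SNC divisor and a line bundle $A$. Write $(X,D)$ for the special fibre, $\Omega=\Omega_X(\log D)$ and $\cK=\det\Omega$. A \emph{chart} is an affine open $\fU\subset\fX$, with special fibre $U$, together with a frame of $A$ and \'etale coordinates $x_1,\dots,x_n$. We require that some of the $x_i$ are equations for the boundary components meeting $\fU$, and that the others are units.

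For a point $x$ of $\fU$ with values in a ring, and nilpotent elements $\xi_i$ of this ring, let $x\cdot(1+\xi)$ be the point congruent to $x$ with coordinates $x_i(1+\xi_i)$. The value of $g\in\cO(\fU)$ at this point is given by a Taylor series in $\cO(\fU)[[\xi]]$, with linear part $\sum x_i(\partial g/\partial x_i)\xi_i$.

A point $\bar x\in U(R)$ has a unique lift $[\bar x]\in\fU(\bW)$ with coordinates $[\bar x_i]$. We consider the points
\[
x=[\bar x]\cdot u,\qquad u_i=(1,u_{i1},\dots,u_{i\ell})\in1+\bI.
\]
If $\bar x$ avoids $D$, every lift has a unique such expression. We call $j$ the \emph{level} of $u_{ij}$, and put $\wt(u_{ij})=jp^j$.

A coordinate $x'_i$ of a second chart is locally $g$ or $gx_s$ with $g$ a unit. Thus $u'_i$ equals $g(x)/[g(\bar x)]$ or $u_sg(x)/[g(\bar x)]$. Write $d\log x'_i=\sum_sG_{is}\,d\log x_s$. Taylor's formula, \eqref{eq-VV}, and Lemma \ref{lem-witt} for $v=-\wt$ give
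\begin{equation}\label{eq-trans}
u'_{ij}=\sum_sG_{is}^{p^j}u_{sj}+(\text{a polynomial in levels}<j),\qquad\wt(u'_{ij})\le jp^j,
\end{equation}
with coefficients regular on $U\cap U'$. So the schemes $U\times\mathbb A^{n\ell}$ glue to a scheme $J\to X$. The functions of weight at most $M$ form a vector bundle $\cE$ on $X$.

Let $n_j$ be the degree of a monomial in the variables of level $j$. Order the tuples $\mathbf n=(n_\ell,\dots,n_1)$ lexicographically. By \eqref{eq-trans} this defines a filtration of $\cE$ with quotients
\begin{equation}\label{eq-gr}
\mathcal S_{\mathbf n}=\bigotimes_{j=1}^\ell\operatorname{Sym}^{n_j}(\mathrm{Fr}^{j*}\Omega),\qquad\sum jp^jn_j\le M,
\end{equation}
where $\mathrm{Fr}$ is the absolute Frobenius.

\subsection{Degrees of monomials}
For a monomial $u^a$, put $\deg_i(a)=\sum_jp^ja_{ij}$ and $|a|=\sum_i\deg_i(a)$. Put
\[
\lambda=\sum_{j=1}^\ell\frac1j,\qquad\mu=\frac{\lambda M}{n\ell+1},\qquad n'=\frac{n(n+1)}2 .
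\]

\begin{lem}\label{lem-tail}
Let $s>0$ and $0\le e\le n'$. For $M$ large, the sum of $(\mu+|a|)^e$ over the monomials of weight at most $M$ with $|\deg_i(a)-\mu|>s\mu$ is at most $c\exp(-\lambda s/4)\,\mu^e\rk\cE$.
\end{lem}
\begin{proof}
As $M\to\infty$, the point $t=(jp^ja_{ij}/M)$ becomes uniformly distributed in the simplex $\{t\ge0,\ \sum t_{ij}\le1\}$. Put $\rho_i=\deg_i(a)/\mu$, so that $\lambda\rho_i=(n\ell+1)\sum_jt_{ij}/j$.

Realize the uniform distribution as $t_{ij}=E_{ij}/(E_0+\sum E_{ij})$, with independent exponential variables of mean one. The denominator is independent of $t$. So $\lambda(\rho_i-1)$ is the conditional expectation of $\sum_j(E_{ij}-1)/j$ given $t$. By Jensen's inequality,
\[
\mathbb E\exp\Bigl(\pm\frac{\lambda(\rho_i-1)}2\Bigr)\le\prod_j\frac{\exp(\mp1/2j)}{1\mp1/2j}\le\exp\sum_j\frac1{4j^2}<2.
\]
Thus the event $|\rho_i-1|>s$ has probability at most $4\exp(-\lambda s/2)$. As $\lambda\ge1$, we also get $\mathbb E(1+\sum\rho_i)^{2e}\le c$. Now apply the Cauchy-Schwarz inequality.
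\end{proof}

\section{Setting}\label{s-setting}

We call a very ample line bundle $A$ \emph{adapted} to $(X,D)$ if $\Omega\otimes A$, $\Omega^\vee\otimes A$ and all $A(\pm D')$ with $0\le D'\le D$ are globally generated. High multiples of an ample line bundle are adapted. If $A$ is adapted, then $nA\pm\cK$ is globally generated.

\begin{thm}\label{thm-core}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic zero, $D$ an SNC divisor and $A$ an adapted line bundle. For $0<\epsilon\le1$ put $\kappa=\lceil(2/\epsilon)^{c/\epsilon}\rceil$, where $c$ is a suitable computable constant depending only on $n$. Then there is a divisor $Z\in|2^\kappa A|$ containing $D$ with the following properties. Let $Y$ be a smooth projective curve and $\nu:Y\to X$ a morphism with $\nu(Y)\not\subset Z$.
\begin{enumerate}
\item[(i)] We have $(K_X+D)\cdot Y\le|\nu^{-1}(D)|+\epsilon A\cdot Y+\kappa\,g(Y)$.
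\item[(ii)] Suppose that $D=0$, that $\nu$ factors through a smooth projective variety $V$, and that $T_V|_Y(E)$ is ample for an effective divisor $E$ on $Y$. Then $K_X\cdot Y\le\epsilon A\cdot Y+\kappa\deg E$.
\end{enumerate}
\end{thm}

Until Section \ref{s-core} we are in the situation of \S\ref{ss-jets}, with $A$ adapted on the special fibre. Fix a rational $0<\eta\le1$. Put $\ell=\lceil(2/\eta)^{c/\eta}\rceil$ with $c$ large, so that
\begin{equation}\label{eq-lambda}
\lambda\eta\ge c\log(2/\eta).
\end{equation}
The integer $M$ is sufficiently large and divisible, depending on all other data. Put
\[
c_1=n^2+n+2,\qquad\cL=-\mu\cK+c_1\eta\mu A.
\]

A \emph{contact type} is a tuple $m=(m_i)_{i\in I}$ of integers $1\le m_i<p$, indexed by a non-empty set $I$ of components of $D$ with non-empty intersection $D_I$. Put $|m|=\sum m_i$. We fix an ordering of $I$. In a chart meeting $D_I$, number the coordinates so that $x_1,\dots,x_{|I|}$ define these components, and put $m_i=0$ for $i>|I|$. Define
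\[
w_1=u_1^{1/m_1},\qquad w_i=u_iw_1^{-m_i}\quad(i>1).
\]
The substitution $u\mapsto w$ and its inverse have the shape \eqref{eq-trans}, with constant coefficients.

Let $R$ carry an order function, and let $x=[\bar x]u$ with $\bar x\in U(R^\circ)$. We distinguish two kinds of such points, and attach a number $\theta$ to each.
\begin{itemize}
\item $x$ has \emph{class $\beta$} if all $u_i\in\bW^{0,\beta}$. Then $\theta=\beta M$.
\item $x$ has \emph{class $m$} if $v(\bar x_i)\ge m_i$ for all $i$, $w_1\in\bW^{1,0}$, and $w_i\in\bW^{0,0}$ for $i>1$. Then $\theta=\theta_m:=(1+\eta|m|)\mu$.
\end{itemize}
By Lemma \ref{lem-witt}, $x$ is a point with values in the ring $\Lambda=\bW^{0,\beta}$ in the first case, and $\Lambda=\bW^{0,0}$ in the second.

\begin{prop}\label{prop-section}
There is a non-zero $P\in H^0(X,\cE\otimes\cL)$ such that $v(P(x))\ge-\theta$ for every point $x$ of one of these classes. Here $P$ is written in a frame of $\cL$ on the chart.
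\end{prop}

Let $s_0,\dots,s_n\in H^0(\fX,A)$ be such that the functions $z_i=s_i/s_0$ are \'etale coordinates at the generic point of $X$. Put
\[
h=s_0^{2n+1}\,dz_1\wedge\dots\wedge dz_n\in H^0(\fX,\cK+(2n+1)A),\qquad N=n(\ell+1).
\]
The section $h$ vanishes on $D$.

\begin{prop}\label{prop-zero}
Put $B=(2N/\eta)^{cN}$ and assume $p>B$. There is a closed subset $\Sigma\subsetneq X$, whose components have total degree at most $B\cdot A^n$, with the following property. Let $Y$ be a smooth projective curve over $k$, and let $x\in\fX(\bW(k(Y)))$ have reduction $\bar x:Y\to X$ with $h(\bar x)\ne0$. Suppose that for each valuation $\operatorname{ord}_q$, $q\in Y$, the point $x$ has a class with number $\theta_q$, and that
\begin{equation}\label{eq-neg}
\cL\cdot Y+\sum_q\theta_q+(3n+1)\eta\mu\,A\cdot Y<0.
\end{equation}
Then $\bar x(Y)\subset\Sigma$.
\end{prop}

\section{Proof of Proposition \ref{prop-section}}\label{s-section}

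\subsection{The number of sections}
We show that
\begin{equation}\label{eq-many}
h^0(X,\cE\otimes\cL)\ge c^{-1}\eta^{n'}\mu^nA^n\rk\cE.
\end{equation}
Let $\rho:F\to X$ be the bundle of complete flags of quotients $\rho^*\Omega=Q_n\to\dots\to Q_1\to Q_0=0$. It has dimension $n'$. Put
\[
L_i=\det Q_i-\det Q_{i-1},\qquad\hat A=2A+\sum_{i=1}^n(\det Q_i+iA).
\]
Each $\det Q_i+iA$ is globally generated. Hence $\hat A$ is very ample, $\hat A\pm L_i$ is globally generated, and $\hat A^{n'}\ge A^n$.

By \eqref{eq-gr}, the bundle $\rho^*\cE\otimes(-\mu\cK+\eta\mu\hat A)$ has a filtration with quotients
\[
M_a=\eta\mu\hat A+\sum_i(\deg_i(a)-\mu)L_i,
\]
one for each monomial. So its $h^0$ is at least $\sum_a(h^0(M_a)-h^1(M_a))$.

Put $b=\sum_i|\deg_i(a)-\mu|$. If $b\le\eta\mu/2$, then $M_a-\frac12\eta\mu\hat A$ is globally generated. Thus $h^0(M_a)\ge c^{-1}(\eta\mu)^{n'}\hat A^{n'}$. Also $h^1(M_a)=0$ by Fujita's vanishing theorem, which holds in every characteristic \cite[1.4.35--36]{L}.

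For arbitrary $a$, the same theorem gives $h^1(M_a+b\hat A)=0$. Restricting $b$ times to a smooth $\Gamma\in|\hat A|$ and using \eqref{eq-h0}, we get
\[
h^1(M_a)\le b\,h^0(\Gamma,(\eta\mu+2b)\hat A)\le c(\mu+|a|)^{n'}\hat A^{n'}.
\]
Now apply Lemma \ref{lem-tail} with $s=\eta/2n$, and \eqref{eq-lambda}. With $\cV=\rho_*(\eta\mu\hat A)$ we obtain
\begin{equation}\label{eq-flag}
h^0(X,\cE\otimes(-\mu\cK)\otimes\cV)\ge c^{-1}(\eta\mu)^{n'}A^n\rk\cE.
\end{equation}

Take $n$ generically independent sections of $\Omega^\vee\otimes A$. The images of the resulting maps $\Omega\to A^{\oplus i}$ define a section of $\rho$ outside a subset of codimension two. Along this section $\det Q_i$ embeds in $iA$, so $\hat A$ embeds in $c_1A$. Restriction to it gives a homomorphism $\cV\to c_1\eta\mu A$, which extends to $X$. Every point of $F$ lies on such a section. Hence $\cV$ embeds in a sum of $\rk\cV$ copies of $c_1\eta\mu A$. Since $\rk\cV\le c\mu^{n'-n}$, \eqref{eq-flag} implies \eqref{eq-many}.

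\subsection{Conditions along the boundary}
The bound for points of class $\beta$ holds for every section, by the definition of the weight. It remains to treat the classes $m$.

Fix a contact type $m$. On a chart meeting $D_I$, let $\mathrm{Fil}^s$ be the $\cO(U)$-span of the functions
\[
x^bw^a,\qquad b\in\mathbb N^{I},\quad m\cdot b-\deg_1(a)\ge s.
\]
This multiplicative filtration defines an order function, for which the universal point has class $m$.

The filtration does not depend on the chart. Indeed, near a point of $D_I$ the universal point has values in $\bW^{0,0}$, so $g(x)/[g(\bar x)]\in\bW^{0,0}$ for every unit $g$. For a second chart this gives $w'_1\in w_1\bW^{0,0}$, and $w'_i\in\bW^{0,0}$ for $i>1$. Thus $\mathrm{Fil}'^s\subset\mathrm{Fil}^s$, and equality follows by symmetry. Away from $D_I$ every $\mathrm{Fil}^s$ is the whole sheaf.

Put $\mathcal Q_m=\cE/(\cE\cap\mathrm{Fil}^{-\theta_m})$. A section that maps to zero in $\mathcal Q_m\otimes\cL$ satisfies the required bound at all points of class $m$. We estimate $h^0(\mathcal Q_m\otimes\cL)$.

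Let $\Omega'\subset\Omega|_{D_I}$ be the kernel of the surjection $\sum m_i\operatorname{Res}_i:\Omega|_{D_I}\to\cO_{D_I}$. Filter $\mathcal Q_m$ first by $\mathbf n$, then by the monomials $x^b$, and then by the exponents $(a_{1j})_j$. In each chart all these filtrations are spanned by monomials $x^bw^a$. The quotients are therefore the bundles
\[
\cO_{D_I}\bigl(-\textstyle\sum b_iD_i\bigr)\otimes\bigotimes_j\operatorname{Sym}^{n_j-a_{1j}}(\mathrm{Fr}^{j*}\Omega'),
\qquad m\cdot b<\deg_1(a)-\theta_m.
\]
Since $A$ is adapted, $\Omega'$ is a subbundle of a sum of copies of $A$. So each quotient, twisted by $\cL$, embeds in a sum of copies of $c(\mu+|a|)A|_{D_I}$. By general projection we may take the number of copies equal to its rank. For a given $a$ there are at most $|a|^{|I|}$ choices of $b$. By \eqref{eq-h0} and Lemma \ref{lem-tail},
\begin{align*}
h^0(\mathcal Q_m\otimes\cL)&\le c\deg(D_I)\sum_{\deg_1(a)>\theta_m}(\mu+|a|)^n\\
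&\le c\deg(D_I)\exp(-\lambda\eta|m|/4)\,\mu^n\rk\cE.
\end{align*}
As $A-\sum_{j\notin I}D_j$ is nef, we have $\sum_{j\notin I}\deg D_{I\cup\{j\}}\le\deg D_I$. Hence $\sum_I\deg D_I\le nA^n$. Summing over the finitely many contact types, we find at most $c\exp(-\lambda\eta/4)\mu^nA^n\rk\cE$ linear conditions. By \eqref{eq-lambda} this is less than the lower bound \eqref{eq-many}. \qed

\section{Proof of Proposition \ref{prop-zero}}\label{s-zero}

\subsection{Translation by Witt vectors}
On $\fX^\circ=\{h\ne0\}$ the map $z$ is \'etale and the boundary is empty. The part $J^\circ$ of $J$ over $X^\circ$ represents $R\mapsto\fX^\circ(\bW(R))$. Write $z_i(x)=(z_{i0},\dots,z_{i\ell})$. Then $J^\circ=X^\circ\times\mathbb A^{n\ell}$, with fibre coordinates $z_{ij}$ ($j\ge1$), and $\dim J^\circ=N$. For nilpotent $\tau=(\tau_1,\dots,\tau_n)$, let $x+\tau$ be the point congruent to $x$ with $z(x+\tau)=z(x)+\tau$.

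\begin{lem}\label{lem-newton}
On each chart there is $\Psi\in\cO(\fU)[[T_1,\dots,T_n]]^n$ without constant term such that $x+\tau=x\cdot(1+h\Psi(\tau/h^2))$.
\end{lem}
\begin{proof}
The matrix $G=(s_0^2x_j\,\partial z_i/\partial x_j)$ is regular on $\fU$, and $h=s_0\det G$. By Taylor's formula,
\[
s_0\bigl(z(x\cdot(1+s_0\xi))-z(x)\bigr)=G\xi+O(\xi^2)
\]
in $\cO(\fU)[[\xi]]^n$. Put $\xi=(\det G)\xi'$. The equation to be solved becomes $\xi'+O(\xi'^2)=s_0^3\operatorname{adj}(G)\tau/h^2$, again with coefficients in $\cO(\fU)$. The series on the left has a compositional inverse.
\end{proof}

The sections $h$ and $s_0$ give a frame $e^\circ$ of $\cL$ on $X^\circ$. Using this frame, define sections $\partial^aP$ of $\cL$ on $J^\circ$ by
\[
P(x+\tau)=\sum_a\partial^aP(x)\prod_{i,j}\tau_{ij}^{a_{ij}},\qquad|a|=\sum_{i,j} p^ja_{ij}.
\]
Here $\tau_{ij}$, $0\le j\le\ell$, are the Witt components of $\tau_i$.

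\begin{lem}\label{lem-cauchy}
Let $(K,v)$ be a valued field over $k$, and let $x\in J^\circ(K)$ have a class with number $\theta$. Then, in the frames of the chart,
\[
v(\partial^aP(x))\ge-\theta-(2\ell+2)|a|\,v(h(\bar x)).
\]
\end{lem}
\begin{proof}
Put $\bar h=h(\bar x)$. Since $(h(x)-[\bar h])^{\ell+1}=0$, the element $h(x)$ divides $[\bar h]^{\ell+1}$ in $\Lambda$. Let $R=K[\sigma_{ij}]/(\sigma)^t$ with $t$ large. Extend $v$ to $R$ by taking the minimum over the coefficients.

Take $\tau=[\bar h]^{2\ell+2}\sigma$, so that $\tau_{ij}=\bar h^{(2\ell+2)p^j}\sigma_{ij}$. By Lemma \ref{lem-newton}, $x+\tau=x\cdot(1+h(x)\xi)$ with nilpotent $\xi_i\in\Lambda(R)$. So each $u_i$ is multiplied by a unit of $\Lambda(R)$, and $x+\tau$ has the same class as $x$. The values of $h$ and $s_0$ at the reduction are multiplied by units of $R^\circ$. Hence so is the ratio of $e^\circ$ to the frame of the chart. Now apply Proposition \ref{prop-section} to $x+\tau$ and take the coefficient of $\sigma^a$.
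\end{proof}

Let $\mathcal I_s$ be the ideal on $J^\circ$ generated by the $\partial^aP$ with $|a|\le s$, and put $\omega=\eta\mu/(2\ell+2)$.

\begin{lem}\label{lem-deg}
For $s\le\omega$, the ideal $\mathcal I_s$ is generated by sections of the line bundle $cMA+\sum_{j=1}^\ell(M/p^j)H_j$ on $X\times(\PP^n)^\ell$. Here $H_j$ is the hyperplane class of the $j$-th factor $\PP^n$.
\end{lem}
\begin{proof}
Give $z_{ij}$ the weight $jp^j$. By Lemmas \ref{lem-witt} and \ref{lem-newton}, $P$ and all $\partial^aP$ have weight at most $M$. This bounds the degree in each factor $\PP^n$.

Next let $E$ be a component of $\operatorname{div}h$, of multiplicity $\gamma$. Let $v$ be the Gauss extension of $\operatorname{ord}_E$ with $v(z_{ij})=0$ for $j\ge1$. Let $x$ be the generic point of $J^\circ$, written in a chart meeting $E$. By Lemma \ref{lem-witt}, $h([\bar x])^{-1}\in\bW^{\gamma,\gamma}$. As $hz_i$ is regular on the chart, both $z([\bar x])$ and $z(x)$ have entries in $\bW^{\gamma,\gamma}$. Hence the entries of $(z(x)-z([\bar x]))/h([\bar x])^2$ lie in $\bI\cap\bW^{3\gamma,\gamma}\subset\bW^{0,4\gamma}$.

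By Lemma \ref{lem-newton}, $x$ has class $4\gamma$. By Lemma \ref{lem-cauchy}, the coefficients of $\partial^aP$ are sections of $\cL+5M\operatorname{div}h$ when $|a|\le\omega$. Finally, $cMA-\cL-5M\operatorname{div}h$ is globally generated.
\end{proof}

Let $x$ be as in Proposition \ref{prop-zero}, and let $|a|\le\omega$. We have $\operatorname{div}h\cdot Y\le(3n+1)A\cdot Y$. By Lemma \ref{lem-cauchy} and \eqref{eq-neg}, the rational section $\partial^aP(x)$ of $\bar x^*\cL$ has too few poles to be non-zero. So $x$ lies in $V(\mathcal I_\omega)$. It remains to bound the projection of $V(\mathcal I_\omega)$ to $X$.

\subsection{The zero estimate}
The Witt addition law is homogeneous. So $\partial^b\partial^a$ is a linear combination of operators $\partial^{a'}$ with $|a'|=|a|+|b|$.

Let $\partial_{ij}$ be the invariant derivation given by the coefficient of $\tau_{ij}$, and let $\mathfrak g_j$ be the span of $\partial_{1j},\dots,\partial_{nj}$. For $j<\ell$, the invariant derivation $\partial_{ij}^p$ is a multiple of $\partial_{i,j+1}$, by homogeneity. We have $\partial_{ij}z_{ij}=1$ and $\partial_{ij}z_{i,j+1}=-z_{ij}^{p-1}$. Since $-(p-1)!=1$ in $k$, we get
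\begin{equation}\label{eq-ppower}
\partial_{ij}^p=\partial_{i,j+1}.
\end{equation}

The $N+1$ sets $V(\mathcal I_{i\omega/N})$, $0\le i\le N$, are decreasing and have dimension less than $N$. So every point of $V(\mathcal I_\omega)$ lies on a common irreducible component $Z$ of $V(\mathcal I_s)$ and $V(\mathcal I_{s+\omega/N})$, for one of $N$ values of $s$. Fix such a $Z$. Let $e$ be its codimension, and $\operatorname{mult}Z$ the length of $\cO/\mathcal I_s$ at its generic point.

Let $Z_j$ be the closure of the image of $Z$ in $X\times(\PP^n)^j$. Put $d_0=\dim Z_0$, $d_j=\dim Z_j-\dim Z_{j-1}$ for $j\ge1$, and $\phi=\sum_jj(n-d_j)$.

\emph{Upper bound.} The projection formula gives $\overline Z\cdot A^{d_0}\prod_{j\ge1} H_j^{d_j}\ge\deg Z_0$. Cut by $e$ general combinations of the generators in Lemma \ref{lem-deg}. B\'ezout's theorem for isolated components (as in \cite[\S2]{F}) then gives
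\begin{equation}\label{eq-bezout}
\sum_Z\operatorname{mult}Z\cdot\deg Z_0\le c\,N!\,M^ep^{-\phi}A^n,
\end{equation}
where the sum is over the $Z$ with given $s$ and $(d_j)$.

\emph{Lower bound.} Let $y$ be a general closed point of $Z$. The $\tau_{ij}$ are local coordinates at $y$. Going down from level $\ell$ to level $0$, choose greedily among them a system of local coordinates on $Z$. Call the $e$ remaining ones \emph{transversal}. The space $T_yZ\cap\bigoplus_{i<j}\mathfrak g_i$ injects into the tangent space of $Z_{j-1}$ at a smooth point. So the number of chosen coordinates of level at least $j$ is
\begin{equation}\label{eq-pivot}
\dim Z-\dim\Bigl(T_yZ\cap\bigoplus_{i<j}\mathfrak g_i\Bigr)\ge\sum_{i\ge j}d_i\qquad(1\le j\le\ell).
\end{equation}
Summing over $j$, we see that the levels of the transversal coordinates have sum $\phi'\le\phi$.

If $Z_0=X$, then $\phi'\le\phi-1$. Otherwise equality holds in \eqref{eq-pivot} for $j=1$, and $\mathfrak g_0$ is tangent to $Z$. A derivation that preserves the ideal of $Z$ has a $p$-th power that preserves it too. By \eqref{eq-ppower} all $\mathfrak g_j$ are then tangent to $Z$, which contradicts $Z\ne J^\circ$.

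At $y$ the scheme $V(\mathcal I_s)$ is Cohen-Macaulay with smooth support $Z$. So $\operatorname{mult}Z$ is the length of the slice on which the chosen coordinates vanish. Since $y\in V(\mathcal I_{s+\omega/N})$, the Taylor series of the generators of $\mathcal I_s$ contain only monomials $\tau^b$ with $|b|>\omega/N$. Counting the other monomials in the transversal coordinates, we obtain
\begin{equation}\label{eq-mult}
\operatorname{mult}Z\ge(\omega/N^2)^ep^{-\phi'}.
\end{equation}

We have $MN^2/\omega\le2N^4/\eta$. So \eqref{eq-bezout} and \eqref{eq-mult} give
\[
\sum_Zp^{\phi-\phi'}\deg Z_0\le c\,N!\,(2N^4/\eta)^NA^n.
\]
As $p>B$, no $Z_0$ equals $X$. There are at most $N(n+1)^{\ell+1}$ choices of $s$ and $(d_j)$. Hence the union $\Sigma$ of all the $Z_0$ has total degree at most $B\cdot A^n$. \qed

\section{Proof of Theorem \ref{thm-core}}\label{s-core}

\subsection{Reduction modulo $p$}
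We may assume that $\epsilon$ is rational. Put $\eta=\epsilon/(c_1+3n+2)$, and take $\kappa\ge8(n\ell+1)\ge8M/\mu$. Choose general $s_0,\dots,s_n$ and define $h$ as before. Call $\nu:Y\to X$ \emph{bad} if $\nu^*h\ne0$ and $\nu$ violates (i) or (ii).

For $j\ge n+2$ the bundle $jA-K_X$ is ample. By Kodaira vanishing, the direct image of $(2n+2)A$ under a finite linear projection to $\PP^n$ is $0$-regular. It is therefore globally generated, and its rank is $A^n$. Hence for an integer $t$ of size $cB$ we have
\begin{equation}\label{eq-t}
h^0(X,tA)\ge A^n\binom{t-n-2}{n}>nBA^nt^{n-1}.
\end{equation}
We claim that a non-zero section of $tA$ vanishes on all bad curves. This proves the theorem, because $\operatorname{div}h$ lies in a member of $|(3n+1)A|$, and $t+3n+1\le2^\kappa$ if the constant in $\kappa$ is large enough.

Suppose the claim is false. Then the restriction map from $H^0(X,tA)$ to finitely many bad curves is injective. On each of these curves $Y$ choose a non-constant function $f$ of degree at most $g(Y)+1$. Its ramification indices satisfy $\sum(e_q-1)\le4g(Y)$.

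Spread all data out over a finitely generated ring that is smooth over $\mathbb Z$. After localizing, we may assume the following.
\begin{itemize}
\item The points of $\nu^{-1}(D)$ and the ramification points of $f$ extend to disjoint sections, with constant contact orders and ramification indices.
\item Smoothness, the SNC condition, adaptedness, the ampleness in (ii) and the non-vanishing of $\nu^*h$ hold on every fibre.
\item The restriction map is injective on every fibre.
\end{itemize}
Take a closed point whose characteristic $p$ exceeds $B$ and all contact orders and ramification indices. Lift it to a $W$-point and change base. We show below that the reduction of each of our curves lies in $\Sigma$. Then \eqref{eq-h0} and the injectivity contradict \eqref{eq-t}.

\subsection{Curves violating (i)}
Let $y\in Y(\bW(k(Y_k)))$ be the lift of the generic point of $Y_k$ with $f(y)=[\bar f]$, and put $x=\nu(y)$. Let $q\in Y_k$ be a closed point. Replacing $f$ by $1/f$ if necessary, we assume that $f$ is regular at $q$. Take a section through $q$, namely the distinguished one if there is one, and a local equation $s$ for it. In a chart at $\nu(q)$ we have $\nu^*x_i=s^{m_i}g_i$ with units $g_i$. So
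\begin{equation}\label{eq-u}
u_i=\sigma^{m_i}\,g_i(y)/[\bar g_i],\qquad\sigma=s(y)/[\bar s].
\end{equation}

If $f$ is \'etale at $q$, then $y$ has values in $\bW^{0,0}$, and $\sigma\in\bW^{1,0}$. By \eqref{eq-u}, $x$ has class $0$ if $\nu(q)\notin D$, and class $m$ otherwise.

If $f$ has index $e_q>1$, pass to an \'etale neighbourhood and choose $s$ with $s^{e_q}=f-a$, where $a\in W$. Then
\[
\sigma^{e_q}=([\bar f]-a)/[\bar s]^{e_q}\in1+(\bI\cap\bW^{e_q,0})\subset\bW^{0,e_q}.
\]
So $\sigma\in\bW^{0,e_q}$, and $y$ has values in this ring by Lemma \ref{lem-witt}. By \eqref{eq-u}, $x$ has class $e_q$, and $e_q\le2(e_q-1)$.

Altogether
\[
\sum_q\theta_q\le\mu\bigl(|\nu^{-1}(D)|+\eta D\cdot Y\bigr)+8Mg(Y).
\]
As $D\cdot Y\le A\cdot Y$, the failure of (i) implies \eqref{eq-neg}. So $\nu(Y_k)\subset\Sigma$.

\subsection{Curves violating (ii)}
We lift $Y_k\to V_k$ to a rational section of the jet space of $V$ which has class $\operatorname{ord}_qE$ at every $q$. By Lemma \ref{lem-witt} this condition does not depend on the chart.

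Suppose the levels below $j$ have been chosen. By \eqref{eq-trans}, the admissible local choices at level $j$ form a torsor under $\mathrm{Fr}^{j*}(T_V|_{Y_k}(jE))$. This bundle is ample, so a high Frobenius pull-back of it has no $H^1$. We may therefore continue after replacing $Y_k$ by a purely inseparable cover and $E$ by its pull-back. This replacement preserves the failure of (ii).

The image of the lift in $\fX$ has class $\operatorname{ord}_qE$ at each $q$, because the coordinates of all charts are units. So $\sum\theta_q=M\deg E$, and \eqref{eq-neg} holds again. \qed

\section{Proof of Theorem \ref{thm-main}, Corollary \ref{cor-main} and Theorem \ref{thm-lang}}\label{s-main}

\subsection{From degree bounds to equations}\label{ss-eq}
Fix $(X,D,A)$ and integers $m,b\ge1$. By Hilbert schemes, resolution and Noetherian induction, one can compute finitely many smooth projective families $\cV\to T$ over smooth irreducible bases, with morphisms $\ev:\cV\to X$, that have the following properties.
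\begin{itemize}
\item Each fibre $V_t$ maps birationally onto its image. Every $m$-dimensional subvariety of degree at most $b$ not contained in $D$ is such an image.
\item $\mathcal D=\ev^{-1}(D)$ is relatively SNC, and a line bundle $A'$ on $\cV$ is adapted to every fibre $(V_t,D_t)$.
\item For some integer $a$ there is $G\in|a\,\ev^*A-A'|$, containing no fibre, such that $\ev$ embeds each $V_t\setminus G$ in $X$.
\end{itemize}
We call this a \emph{list for $(m,b)$}.

\begin{prop}\label{prop-eq}
Given $(X,D,A,\epsilon)$, one can compute a proper closed subset $Z\supset D$ and a number $\kappa'$ such that
\begin{equation}\label{eq-weak}
(K_X+D)\cdot Y\le|\nu^{-1}(D)|+\epsilon A\cdot Y+\kappa'g(Y)
\end{equation}
for all $\nu:Y\to X$ with $\nu(Y)\not\subset Z$.
\end{prop}
\begin{proof}
For $m=\dim X,\dots,0$ we compute $Z$, $\kappa'$ and $b$ with the following property: every curve outside $Z$ that violates \eqref{eq-weak} lies in a subvariety of dimension at most $m$ and degree at most $b$. The first case is trivial. The case $m=0$ is the proposition, since constant maps satisfy \eqref{eq-weak}.

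To pass from $m$ to $m-1$, take a list for $(m,b)$. Add to $Z$ the closure of the set of critical values of each $\ev$. This is the closure of the whole image if $\ev$ is not dominant. By generic smoothness $Z$ remains proper.

Consider a violating curve outside $Z$ that lies in $\ev(V_t)$. If it lies in $\ev(G\cap V_t)$, whose components have computably bounded degree, we are done. Otherwise it lifts to $V_t$. The map
\[
T_{V_t}(-\log D_t)|_Y\to T_X(-\log D)|_Y
\]
is then injective. Since $\ev$ is submersive at the generic point of $Y$, the trivial bundle $T_tT\otimes\cO_Y$ maps generically onto the cokernel. So the cokernel has non-negative degree, that is,
\[
(K_X+D)\cdot Y\le(K_{V_t}+D_t)\cdot Y.
\]
Also $A'\cdot Y\le aA\cdot Y$. Increase $\kappa'$ so that it is at least the constant $\kappa$ of Theorem \ref{thm-core} for dimension $m$ and $\min(1,\epsilon/a)$. Then the lifted curve violates Theorem \ref{thm-core}(i) on $V_t$, so it lies in a member of $|2^\kappa A'|_{V_t}|$. The images of the components of this divisor have dimension less than $m$ and computably bounded degree.
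\end{proof}

\subsection{Rational curves}
Let $V$ be smooth and projective. Call a divisor $L$ on $V$ \emph{controlled} if, given a big divisor $H$ and $\epsilon>0$, one can compute a proper closed subset outside which all maps from $Y=\PP^1$ satisfy $L\cdot Y\le\epsilon H\cdot Y$. The algorithms below are uniform in $V$ and $L$.

\begin{lem}\label{lem-line}
Every invertible subsheaf $L\subset\Omega_V$ is controlled.
\end{lem}
\begin{proof}
Let $f$ be a dominant rational map from $V$ with geometrically integral generic fibre. Let $\cN_f\subset\Omega_V$ be the saturation of the sheaf of forms pulled back from the target. We first show that $\det\cN_f$ is controlled.

By \cite[Theorem 2.1]{AK} we can find a birational morphism $\varpi:V'\to V$ and a toroidal model $f':(V',D_{V'})\to(X',D')$ of $f$, between smooth projective SNC pairs. In particular $f'^*\Omega_{X'}(\log D')$ is a subbundle of $\Omega_{V'}(\log D_{V'})$. A local generator of its determinant has a pole along each component of $f'^{-1}(D')$. On the other hand, $\varpi^*\det\cN_f$ consists of regular forms. Hence
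\[
f'^*(K_{X'}+D')-f'^{-1}(D')-\varpi^*\det\cN_f
\]
is effective. The number $f'^{-1}(D')\cdot Y$ is at least the number of points of $Y$ mapping to $D'$. Now apply Proposition \ref{prop-eq} to $(X',D')$ with $g(Y)=0$. A multiple of $\varpi^*H$ exceeds the pull-back of an ample divisor of $X'$ by an effective divisor, so $\det\cN_f$ is controlled.

Next let $\alpha\ne0$ be a movable curve class with $\det\cN_f\cdot\alpha\le0$ for all $f$. Let $\mathcal F\subset T_V$ be the part of the Harder-Narasimhan filtration with positive $\alpha$-slopes. By Campana and P\u aun \cite[Theorems 1.1 and 1.4]{CP}, $\mathcal F$ is a foliation with algebraic leaves. So its annihilator is some $\cN_f$. The slopes of $\cN_f$ are non-negative and its degree is at most zero, so they all vanish. The slopes of $\Omega_V/\cN_f$ are negative. Hence $L\cdot\alpha\le0$.

The movable cone is dual to the pseudo-effective cone \cite{BDPP}. So $-L$ lies in the closed cone generated by the effective classes and the classes $-\det\cN_f$. Thus there are finitely many $f_i$ and rational $a_i\ge0$ such that
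\[
\tfrac\epsilon2H-L+\sum a_i\det\cN_{f_i}
\]
is big. We find them by search, together with an effective $\mathbb Q$-divisor equivalent to this class. The lemma now follows from the first part of the proof.
\end{proof}

\begin{lem}\label{lem-nef}
Given $V$, a big divisor $H$ and $\epsilon>0$, one can compute a proper closed subset of $V$ with the following property. For every $\varphi:\PP^1\to V$ outside it, all summands of $\varphi^*T_V$ have degree at least $-\epsilon\deg\varphi^*H$.
\end{lem}
\begin{proof}
We may assume that $H$ is ample. Let $\mathbf P$ be the bundle of lines in $\Omega_V$, with tautological subbundle $L$. Choose $a$ such that $aH-L$ is ample. A violating curve lifts to $\mathbf P$ with $L\cdot Y>\epsilon H\cdot Y$, and hence with $L\cdot Y>(\epsilon/a)(aH-L)\cdot Y$.

We process irreducible closed subsets $G\subset\mathbf P$, starting with $\mathbf P$. If $G$ does not dominate $V$, we add its image to the output. Otherwise $L$ is a subsheaf of $\Omega_{\widetilde G}$ on a resolution $\widetilde G$. Lemma \ref{lem-line} then gives a proper closed subset of $G$ containing all lifted violating curves that lie in $G$. We process its components in turn. The dimension drops, so the procedure stops.
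\end{proof}

\subsection{Proof of Theorem \ref{thm-main} and Corollary \ref{cor-main}}\label{ss-main}
First assume $D=0$. Let $\nu$ violate \eqref{eq-main}, and let $f:Y\to\PP^1$ have degree $e\le r$. Embed $Y$ in $\PP^3$ with degree $2g(Y)+1$. The fibres of $f$ define a morphism
\[
\varphi:\PP^1\to\operatorname{Hilb}^e(X\times\PP^3),
\]
and $Y$ is the pull-back of the universal family. For a fixed large $j$, the Pl\"ucker degree of $\varphi$ is
\[
\deg f_*\bigl((A\boxtimes\cO(1))^{j}|_Y\bigr)\le j(A\cdot Y+2g(Y)+1).
\]
Since $2g(Y)-2<K_X\cdot Y$, this is at most a computable multiple of $A\cdot Y$.

For each $e\le r$ we process irreducible closed subsets $G$ of the Hilbert scheme, starting with its components. Let $\widetilde G$ be a resolution, $\mathcal U\to\widetilde G$ the universal family, and $\ev:\mathcal U\to X$ the projection. Add to $Z$ the closure of the critical values of $\ev$ on the smooth locus of $\mathcal U$. Put $\epsilon'=\epsilon/(r\dim X)$. Lemma \ref{lem-nef} gives a proper closed subset $G'\subset G$ with the following property. If $\varphi(\PP^1)$ lies in $G$ but not in $G'$, then $\varphi$ lifts to $\widetilde G$, and all summands of $\varphi^*T_{\widetilde G}$ have degree at least $-\epsilon'A\cdot Y$.

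For such a $\varphi$, the curve $Y\subset\mathcal U\times\PP^1$ is the flat pull-back of the graph of $\varphi$. So it is regularly embedded, with normal bundle $f^*\varphi^*T_{\widetilde G}$. As $Y$ is smooth, $\mathcal U\times\PP^1$ is smooth along $Y$. If $\nu(Y)\not\subset Z$, the differential of $\ev$ gives a generically surjective map
\[
f^*\varphi^*T_{\widetilde G}\to\nu^*T_X/T_Y.
\]
Taking degrees, we get $2g(Y)-2-K_X\cdot Y\ge-\epsilon A\cdot Y$, contrary to assumption. So it remains only to process the components of $G'$, and the procedure stops.

For general $D$ we use Kawamata's covering \cite[4.1.12]{L}. For a large integer $m$, find a finite morphism $\varpi:X'\to X$ with $X'$ smooth, such that all multiplicities of $\varpi^*D$ are at least $m$. Its ramification divisor satisfies $R\ge(1-1/m)\varpi^*D$. Suppose that $\nu(Y)$ is not in the branch locus. Let $Y'$ be the normalization of a component of $Y\times_XX'$, of degree $\delta$ over $Y$. Its gonality is at most $r\deg\varpi$.

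The fibre product is a reduced Gorenstein curve, with dualizing sheaf the pull-back of $K_Y+R$. So the ramification divisor of $Y'\to Y$ is at most $R|_{Y'}$. Its part over $\nu^{-1}(D)$ has degree at most $\delta|\nu^{-1}(D)|$. The part of $R|_{Y'}$ over $\nu^{-1}(D)$ has degree at least $\delta(1-1/m)D\cdot Y$. Therefore
\[
K_{X'}\cdot Y'-(2g(Y')-2)\ge\delta\Bigl(\bigl(K_X+(1-\tfrac1m)D\bigr)\cdot Y-(2g(Y)-2)-|\nu^{-1}(D)|\Bigr).
\]
Choose $m$ with $\frac\epsilon2A-\frac1mD$ ample. Apply the case $D=0$ to $(X',\varpi^*A,\epsilon/2,r\deg\varpi)$. Let $Z$ be the image of the resulting set, together with $D$ and the branch locus. This proves Theorem \ref{thm-main}.

A curve of degree $e\le r$ over $C$ has gonality at most $r(g(C)+1)$. It also satisfies $|\nu^{-1}(D)|\le e(N_S^{(1)}(D,Y)+|S|)$. Dividing \eqref{eq-main} by $e$ gives Corollary \ref{cor-main}. \qed

\subsection{Proof of Theorem \ref{thm-lang}}
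By \cite[Theorem 1.3]{HMX} there is an integer $m(n)$ such that $|m(n)(K+D)|$ is birational for every projective SNC pair of log general type of dimension at most $n$. With this integer built into the algorithm, we can decide whether such a pair is of log general type.

(1) We process subvarieties $V\not\subset D$ that dominate $C$, starting with $X$. If $V$ is a curve, we take $c\ge h_A(V)$. Otherwise take a resolution $V'$ on which the inverse image $D'$ of $D$ is SNC. If $K_{V'}+D'$ is not big over $C$, we output $V$.

If it is big over $C$, choose an ample $A'$ with $A'-A$ nef. Find $\epsilon>0$, an integer $b$ and an effective $\mathbb Q$-divisor
\[
G\sim_{\mathbb Q}K_{V'}+D'+b\cdot(\text{a fibre})-2\epsilon A'.
\]
Proposition \ref{prop-eq} gives $Z$ and $\kappa'$ such that the curves outside $Z\cup G$ satisfy
\[
\epsilon A\cdot Y\le|\nu^{-1}(D)|+\kappa'g(\widetilde Y)+be.
\]
Dividing by $e$ and using $d_C(Y)\ge0$, we get the required inequality with a computable $c$. We then process the components of the image of $Z\cup G$ and of the exceptional locus. The dimension drops, so the procedure stops.

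(2) We need the following lemma.

\begin{lem}\label{lem-sp}
In Theorem \ref{thm-core}, assume that $D=0$ and that $K_X-2\epsilon A\sim_{\mathbb Q}G$ with $G$ effective. Then $\Sp(X)\subset Z\cup G$.
\end{lem}
\begin{proof}
Let $V$ be a resolution of a subvariety of dimension $m>0$ that is not of general type. By Theorem \ref{thm-core}(i), all rational curves lie in $Z\cup G$. So we may assume that $V$ is not uniruled. Then $K_V$ is pseudo-effective \cite{BDPP}.

For rational $\delta>0$, the big divisor $K_V+\delta A$ has a canonical model $(V_\delta,H)$ by \cite{BCHM}, and $V\dashrightarrow V_\delta$ is a birational contraction. A general complete intersection curve $Y$ of high degree for $H$ lies in the open set where $V_\delta$ and $V$ agree. By Miyaoka's generic semipositivity theorem for non-uniruled normal varieties \cite{M87}, $\Omega_V|_Y$ is nef. The Khovanskii-Teissier inequality on a common resolution gives
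\[
\frac{K_V\cdot Y}{A\cdot Y}\le\frac{H^m}{A\cdot H^{m-1}}\le\Bigl(\frac{\operatorname{vol}(K_V+\delta A)}{A^m\cdot V}\Bigr)^{1/m}.
\]
The right side tends to zero with $\delta$, because $K_V$ is not big. So for small $\delta$, after replacing $Y$ by a finite cover, there is an effective $E$ with
\[
\deg E=K_V\cdot Y+1<\epsilon A\cdot Y/\kappa.
\]
As $T_V\simeq\wedge^{m-1}\Omega_V\otimes K_V^{-1}$, the bundle $T_V|_Y(E)$ is ample. By Theorem \ref{thm-core}(ii), $Y$ maps into $Z\cup G$. These curves cover a dense subset of $V$.
\end{proof}

For $m=\dim X,\dots,0$ we compute a closed set $\Sigma\subset\Sp(X)$ and a number $b$ with the following property: each subvariety not of general type lies in $\Sigma$, or in a subvariety of dimension at most $m$ and degree at most $b$. For $m=0$ this says that $\Sigma=\Sp(X)$.

For the inductive step take a list for $(m,b)$. Its construction does not need $X$ to be smooth. If the generic fibre of a family is not of general type, then no fibre is, by Siu's invariance of plurigenera. In that case we add the closure of $\ev(\cV)$ to $\Sigma$.

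Otherwise, after stratifying the base, we find $\epsilon>0$ and an effective $\mathbb Q$-divisor equivalent to $K_{\cV/T}-2\epsilon A'$ that contains no fibre. By Lemma \ref{lem-sp}, each $\Sp(V_t)$ lies in a divisor of computably bounded degree. Its image, together with $\ev(G\cap V_t)$, gives the bound for $m-1$. \qed

\section{Some Remarks}\label{s-rem}

\subsection{Hypersurfaces}
Let $D\subset\PP^n$ be any smooth hypersurface of degree $d\ge n+2$. The bundle $\Omega(2)$ is globally generated, and $\Omega^\vee\simeq\wedge^{n-1}\Omega\otimes\cO(n+1-d)$. So $\cO(2d)$ is adapted. Since $d-n-1\ge d/(n+2)$, Theorem \ref{thm-core} gives
\[
(1-\epsilon)(d-n-1)\deg Y\le|\nu^{-1}(D)|+\kappa\,g(Y)
\]
outside a hypersurface of degree $2^{\kappa+1}d$, where $\kappa$ depends only on $n$ and $\epsilon$.

In the same way $\cO(2d)$ is adapted to the variety $D$ itself. By Lemma \ref{lem-sp}, $\Sp(D)$ lies in a member of $|\cO_D(c(n)d)|$. In particular, the rational and elliptic curves on a smooth surface of degree $d\ge5$ in $\PP^3$ have total degree $O(d^2)$, with a computable absolute constant. The $3d^2$ lines on the Fermat surface show that this order is optimal.

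\subsection{What is not proved}
The bounds in Theorem \ref{thm-core} are explicit, but we have no bound for the running time of the algorithms. For curves of unbounded gonality our coefficient of the genus depends on $\epsilon$. Finally, the proof needs algebraic curves that can be reduced modulo $p$. It gives no height bound over number fields and no second main theorem for entire curves. For the latter on surfaces, see \cite{SMT}.

\end{document}
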